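\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\wt}{\widetilde}
\newcommand{\rmk}{\medskip\noindent{\scshape Remark:~}}

\begin{document}

\title[An open image theorem with polynomial bounds]{An open image theorem with polynomial bounds for abelian varieties with bad reduction}
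\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11F80, 14K15}

\begin{abstract}
Let $A$ be a principally polarized abelian $g$-fold over a number field $K$ with $\End(A_{\Kbar})=\Z$, and suppose $A$ has positive potential toric dimension $s$ at a prime over $p$. Unless $(g,s)$ belongs to a sparse explicit list, we bound the product of the primes $\ell$ for which the mod-$\ell$ Galois image does not contain $\Sp_{2g}(\Z/\ell)$, and the index of the prime-to-$p$ adelic image, by a polynomial in $[K:\Q]$ and the Faltings height of $A$. The bounds are unconditional and involve no auxiliary prime. The main step shows that, in the isogeny class of a power of $A$, ramification at one bad prime controls the degree of the field of moduli.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$, and suppose $\End(A_{\Kbar})=\Z$. Write $G_\ell\leq\GSp_{2g}(\Z/\ell)$ for the image of $\Gal(\Kbar/K)$ acting on $A[\ell]$, write $h(A)$ for the stable Faltings height, and put
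$$H=\max\{2,\,[K:\Q],\,h(A)\}.$$
Serre \cite{S1,S2} proved that $G_\ell$ is the whole group for large $\ell$ if $g$ is odd, $2$ or $6$, and work of Pink \cite{P} covers most other dimensions. Hall \cite{H} proved it in every dimension when $A$ has a fiber of potential toric dimension one, and Gajda and Hindry \cite{GH} treated most other toric dimensions.

These results do not say how large $\ell$ must be. For $g=1$, Masser and W\"ustholz \cite{MW1} gave a bound polynomial in $H$, and Lombardo \cite{L1} bounded the adelic index in the same way; for $g=2$ see \cite{L2}. For $g\geq3$ the published bounds, due to Bisatt and Lombardo \cite{BL} and to Zywina \cite{Z}, depend on the norm of an auxiliary prime whose Frobenius is generic. Zywina bounds that norm under the generalized Riemann hypothesis. Here we dispense with both the auxiliary prime and the Riemann hypothesis when $A$ has a fiber of positive potential toric dimension.

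Call a pair $(g,s)$ {\it exceptional} if some simple Lie algebra $\fg\subsetneq\fsp_{2g}(\C)$ acts irreducibly on $\C^{2g}$ and contains an element of square zero and rank $s\geq 1$.

\begin{theorem}\label{main}
Suppose that, over some finite extension of $K$, the variety $A$ has semistable reduction of toric dimension $s\geq1$ at a prime of residue characteristic $p$, and that $(g,s)$ is not exceptional. There is a constant $c$, depending only on $g$, such that
\begin{enumerate}
\item[(a)] the product of all primes $\ell$ with $G_\ell\not\supseteq\Sp_{2g}(\Z/\ell)$ is at most $H^c$;
\item[(b)] the image of $\Gal(\Kbar/K)$ in $\prod_{\ell\neq p}\GSp_{2g}(\Z_\ell)$ has index at most $H^c$.
\end{enumerate}
\end{theorem}

In particular $G_\ell=\GSp_{2g}(\Z/\ell)$ for every $\ell>H^c$ unramified in $K$. By the classification of quadratic modules \cite{PS} (cf.~\cite{GH}), the exceptional pairs are $(28,12)$ and the following, where $k\geq3$ is odd and $n\geq k$:
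\begin{gather*}
2g=\tbinom{2k}{k},\quad s=\tbinom{2k-2}{k-1};\qquad
2g=\tbinom{2n}{k}-\tbinom{2n}{k-2},\quad s=\tbinom{2n-2}{k-1}-\tbinom{2n-2}{k-3};\\
g=2^t,\quad s\in\{g/2,g\},\quad\text{with }t\geq4\text{ and }t\equiv0,1\bmod 4.
\end{gather*}
Those with $g\leq30$ are $(7,5)$, $(10,6)$, $(16,8)$, $(16,16)$, $(24,14)$ and $(28,12)$. Thus the theorem applies for every $g$ when $s\leq4$, and for every $s\geq 1$ when $g\leq6$. The proof uses only the definition of an exceptional pair.

The difficulty lies in tensor product subgroups such as $\GL_2\otimes\mathrm{SO}_3\leq\GSp_6$. This group is irreducible, so isogeny estimates do not exclude it. It is also compatible with the action of inertia at $\ell$ and at a prime of toric dimension three. The auxiliary prime of \cite{BL,Z} serves to rule out such groups. We use the following result instead.

\begin{theorem}\label{ram}
Suppose $A/K$ has Mumford--Tate group $\GSp_{2g}$ and has bad semistable reduction at a prime $\p$. Let $B/\Kbar$ be a principally polarized abelian variety which admits an isogeny $A^r\to B$ of degree $D$, and let $K(B)$ be its field of moduli over $K$. If every prime of $K(B)$ over $\p$ has ramification index at most $e$, then
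$$[K(B):K]\leq(eH\log 3D)^{c},$$
where $c$ depends only on $g$ and $r$.
\end{theorem}

Section~\ref{sec:proof} deduces theorem~\ref{main} from theorem~\ref{ram}. As in \cite{H} and \cite{GH}, we study the group generated by the conjugates of inertia at the bad prime. Section~\ref{sec:ram} proves theorem~\ref{ram} by the determinant method of Bombieri and Pila \cite{BoP}, in the $p$-adic form of Heath-Brown \cite{HB}. The idea of applying that method on level covers, and of inducting over subvarieties with large monodromy, is due to Ellenberg, Lawrence and Venkatesh \cite{ELV}; see also \cite{BM,C}. The use of functions which are small near prescribed cusps is in the spirit of Runge's method as applied by Bilu and Parent \cite{BiP}.

We obtain no new case of the Mumford--Tate conjecture: for the varieties in theorem~\ref{main} it is proved in \cite{GH}, and what is new is the bound. We do not treat varieties with potentially good reduction everywhere, and in (b) we do not bound the index at $p$.

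\subsection{Notation}

The letters $c$ and $C$ denote positive constants which depend only on $g$ (in section~\ref{sec:ram}, on $g$ and $r$) and may change from line to line. For $y\geq2$ we write $x\preceq y$ to mean $x\leq y^c$. We write $T_\ell$ for the $\ell$-adic Tate module of $A$.

\section{Proof of Main Theorem}\label{sec:proof}

Replacing $K$ by $K(A[12])$ multiplies $H$ by at most $C$. We may therefore assume that $A$ is semistable and that its fiber at some prime $\p\mid p$ has a split torus of dimension $s$. Fix a prime of $\Kbar$ over $\p$, let $I$ be its inertia group, and let $\phi$ be the order of the geometric component group of the fiber.

We recall some facts from \cite{G}. After trivializing $\Z_\ell(1)$, the monodromy pairing gives, for every $\ell$, an element $N=N_\ell\in\fsp(T_\ell)$ of square zero and rank $s$. Its image lies in the toric part of $T_\ell$, and its $s\times s$ minors generate $\phi\Z_\ell$. For $\ell\neq p$ an element $\sigma\in I$ acts as $1+t_\ell(\sigma)N_\ell$, and the map $(t_\ell):I\to\prod_{\ell\neq p}\Z_\ell$ is surjective.

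\begin{lemma}\label{local}
We have $\phi\preceq H$. If $\ell\nmid\phi$, then $I$ acts by scalars on $N(A[\ell])$, and some element of $I$ acts on $A[\ell]$ as $1+N$.
\end{lemma}

\begin{proof}
The character group of the torus, with the monodromy pairing, is a Euclidean lattice of covolume $\sqrt\phi$. Let $\mu$ be the mean of the squared norm over its Voronoi cell. Comparison with a ball gives $\phi^{1/s}\leq C\mu$. Dropping non-negative terms from the formula of de Jong and Shokrieh \cite[Theorem A]{dJS} gives $\mu\leq C[K:\Q](h(A)+C)$. Hence $\phi\preceq H$.

The group $I$ acts on the toric part through the cyclotomic character, so only the last assertion for $\ell=p$ needs proof. Let $\varpi$ be a uniformizer of $K_\p$. Following Raynaud \cite[4.5]{R2}, write the period map in the uniformization of $A$ as a product $u_1u_2$. Here $u_1$ has integral values, and $u_2$ has values in the torus and is given by the powers of $\varpi$ prescribed by the monodromy pairing. The $p$-torsion $F$ of the $1$-motive $u_1$ is finite and flat. A choice of $\varpi^{1/p}$ identifies the groups $A[p]$ and $F$. The actions of $\sigma\in I$ on them differ by $\kappa(\sigma)N$, where $\kappa$ is the Kummer cocycle of $\varpi^{1/p}$.

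Let $u=e_\p p/(p-1)$, where $e_\p$ is the absolute ramification index. The ramification group $I^u$ acts non-trivially on the $p$th roots of $\varpi$. By Fontaine \cite[Th\'eor\`eme A]{F}, the group $I^{u'}$ acts trivially on $F$ for all $u'>u-1$. So a suitable element of $I^u$ acts as $1+N$.
\end{proof}

The next two lemmas contain the group theory we need.

\begin{lemma}\label{lie}
Let $V$ be a symplectic space of dimension $2g$ over an algebraically closed field of characteristic zero or at least $C$. Let $\fg\leq\fsp(V)$ be a Lie subalgebra such that $V$ is a direct sum of copies of one irreducible $\fg$-module, and let $N\in\fg$ have square zero and rank $s$. Then $\fg$ is a direct sum of at most $g$ simple ideals, and $N$ lies in one of them, say $\fg_1$. Moreover $V=V_1\otimes V_2$, where $\fg_1$ acts irreducibly on $V_1$ and trivially on $V_2$. If $\dim V_2=1$, then $\fg=\fsp(V)$.
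\end{lemma}

\begin{proof}
For fixed $g$ the statement is a first-order sentence, so it suffices to prove it over $\C$. There $\fg$ has a faithful irreducible traceless representation. It is therefore semisimple, and the representation is a tensor product of at most $\log_2(2g)\leq g$ representations of simple ideals $\fg_i$. Write $N=\sum N_i$ with $N_i\in\fg_i$. For $i\neq j$ the part of $N^2$ which is traceless in both the $i$th and $j$th tensor factors is $2N_i\otimes N_j$, so only one $N_i$ is non-zero. The last assertion holds because $(g,s)$ is not exceptional.
\end{proof}

\begin{lemma}\label{gen}
Let $N_1,N_2,\dots$ be elements of square zero.
\begin{enumerate}
\item[(i)] If they span $\fsp_{2g}(\F_\ell)$ and $\ell\geq C$, then the $1+N_i$ generate $\Sp_{2g}(\F_\ell)$.
\item[(ii)] If they lie in $\fsp_{2g}(\Z_\ell)$ and their span contains $\ell^a\fsp_{2g}(\Z_\ell)$, then the groups $1+\Z_\ell N_i$ generate a group containing the principal congruence subgroup of level $\ell^{2a+1}$ in $\Sp_{2g}(\Z_\ell)$.
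\end{enumerate}
\end{lemma}

\begin{proof}
We may assume the $N_i$ form a basis of their span. The derivative at the origin of the map $(t_i)\mapsto\prod(1+t_iN_i)$ has that span as its image, so (ii) follows from Hensel's lemma. In (i) the map has bounded degree and is \'etale at the origin, so its image on $\F_\ell$-points generates a subgroup of index at most $C$. A subgroup of index less than $\ell$ contains all elements of order $\ell$, and these generate $\Sp_{2g}(\F_\ell)$.
\end{proof}

If a subgroup of $\GSp(V)$ contains $1+N$ and $2$ is invertible, then the span of the conjugates of $N$ under that subgroup is a Lie algebra. This follows from the identity $\mathrm{Ad}(1+N)-\mathrm{Ad}(1-N)=2\,\mathrm{ad}\,N$, and we use it without comment. We now check the hypothesis of theorem~\ref{ram} (cf.~\cite{GH}).

\begin{lemma}
The Mumford--Tate group of $A$ is $\GSp_{2g}$.
\end{lemma}

\begin{proof}
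Let $\fg$ be its derived Lie algebra, which acts absolutely irreducibly because $\End(A_{\Kbar})=\Z$. The Hodge cocharacter has two weights, so it has a non-trivial component in exactly one simple ideal of $\fg_\C$. Its conjugates generate the Mumford--Tate group, so $\Gal(\overline\Q/\Q)$ permutes the simple ideals transitively. For $\ell\neq p$ we have $N_\ell\in\fg\otimes\Q_\ell$ by \cite[I.6.2]{D}, and the decomposition group at $\ell$ fixes the ideal containing $N_\ell$. By Chebotarev's theorem, every element of $\Gal(\overline\Q/\Q)$ fixes an ideal. A transitive action with this property has only one point, and lemma~\ref{lie} gives $\fg=\fsp_{2g}$.
\end{proof}

For a finite extension $K'/K$, let $\RR_\ell(K')\subseteq\End(T_\ell)$ be the $\Z_\ell$-algebra generated by the $\Gal(\Kbar/K')$-conjugates of $I\cap\Gal(\Kbar/K')$. The following lemma is the only place where theorem~\ref{ram} is used.

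\begin{lemma}\label{irr}
There is a positive integer $M(K')\preceq H[K':K]$ such that $\RR_\ell(K')$ contains $M(K')\,\End(T_\ell)$ for every $\ell$.
\end{lemma}

\begin{proof}
We may assume $K'=K$. Let $a_\ell\leq\infty$ be minimal with $\ell^{a_\ell}\End(T_\ell)\subseteq\RR_\ell$. It suffices to show $n\preceq H$ for every positive integer $n$ dividing $\prod\ell^{a_\ell}$.

Identify $\End(A[n])$ with $A^{2g}[n]$, so that the Galois group acts by left multiplication. Let $B_0$ be the quotient of $A^{2g}$ by the image of $\prod\RR_\ell$. This image is stable under every inertia group over $\p$, so $B_0$ is defined over an extension of $K$ in which $\p$ is unramified. By Zarhin's trick, $B=(B_0\times B_0^\vee)^4$ has a principal polarization over the same field. There is an evident isogeny $A^{16g}\to B$ of degree at most $n^c$. Theorem~\ref{ram} with $e=1$ gives $[K(B):K]\preceq H\log3n$, and $B$ has a model over an extension of $K(B)$ of degree at most $C$.

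The isogeny theorem (\cite{MW2}, \cite[Th\'eor\`eme 1.4]{GR}) bounds the least degree of an isogeny between two isogenous abelian varieties by a polynomial in the height of one of them and the degree of a common field of definition. So there is a second isogeny $\psi:A^{16g}\to B$, of degree $M\preceq H\log3n$.

Use the first isogeny to identify rational Tate modules. Then $\psi$ is given by a matrix in $\GL_{16g}(\Q)$, so $\psi(T_\ell^{16g})$ is stable under the diagonal action of $\End(T_\ell)$. Therefore $M\,\End(T_\ell)$ preserves $T_\ell B$, and hence its summand
$$T_\ell B_0=n^{-1}\bigl(\RR_\ell+n\,\End(T_\ell)\bigr).$$
Since $1\in\RR_\ell$, we get $M\,\End(T_\ell)\subseteq\RR_\ell+n\,\End(T_\ell)$. If $\ord_\ell M<\ord_\ell n\leq a_\ell$ for some $\ell$, Nakayama's lemma contradicts the definition of $a_\ell$. Thus $n\mid M$. It follows that $n\preceq H\log3n$, and so $n\preceq H$.
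\end{proof}

We can now prove part (a) of the theorem.

\begin{lemma}
The product of the primes $\ell$ with $G_\ell\not\supseteq\Sp_{2g}(\F_\ell)$ is $\preceq H$.
\end{lemma}

\begin{proof}
Let $C_0$ be a large constant. It suffices to bound the product over an arbitrary finite set $\mathcal P$ of such primes which satisfy $\ell\geq C_0$ and $\ell\nmid\phi M(K)$.

For $\ell\in\mathcal P$ put $V=A[\ell]\otimes\overline\F_\ell$, and let $\fg$ be the span of the $G_\ell$-conjugates of $N$. It is a Lie algebra by lemma~\ref{local}. The group $G_\ell$ is irreducible by lemma~\ref{irr} and preserves the socle of the $\fg$-module $V$, so this module is semisimple. If it is not isotypic, let $G'_\ell\leq G_\ell$ be the subgroup preserving each isotypic component. If it is isotypic, let $G'_\ell$ be the subgroup preserving each simple ideal of $\fg$. Let $K'$ be the compositum of the fixed fields of the $G'_\ell$, so that $[K':K]\leq((2g)!)^{|\mathcal P|}$.

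We claim that each $\ell\in\mathcal P$ divides $M(K')$. Otherwise $G'_\ell$ is irreducible, so $V$ is isotypic and lemma~\ref{lie} applies. The group $G'_\ell$ normalizes $\fg_1$, hence the algebra $\End(V_1)$ it generates, so $G'_\ell\leq\GL(V_1)\otimes\GL(V_2)$. Inertia acts by scalars on $NV=NV_1\otimes V_2$, so $I\cap\Gal(\Kbar/K')$ maps into the normal subgroup $\GL(V_1)\otimes1$. Its conjugates generate $\End(V)$ by lemma~\ref{irr}, so $\dim V_2=1$. Then $\fg=\fsp(V)$, and lemma~\ref{gen}(i) contradicts $\ell\in\mathcal P$.

Therefore $\prod_{\mathcal P}\ell\leq H^c((2g)!)^{c|\mathcal P|}$ with $c$ independent of $C_0$. If $C_0\geq((2g)!)^{2c}$, this gives $\prod_{\mathcal P}\ell\leq H^{2c}$.
\end{proof}

We turn to part (b). Let $\Gamma_\ell\leq\GSp(T_\ell)$ be the $\ell$-adic image. Let $Q$ be the product of the primes $\ell\neq p$ which are less than $C_0$, divide $\phi$, or satisfy $G_\ell\not\supseteq\Sp_{2g}(\F_\ell)$. We have shown $Q\preceq H$.

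\begin{lemma}\label{depth}
There is a positive integer $M\preceq H$ such that, for every $\ell\mid Q$, the span of the $\Gamma_\ell$-conjugates of $N_\ell$ contains $M\,\fsp(T_\ell)$.
\end{lemma}

\begin{proof}
For $\ell\mid Q$ there is an open subgroup $\Gamma'_\ell\leq\Gamma_\ell$ of index at most $\ell^c$ whose elements are all $g!$-th powers in $\Gamma_\ell$. Indeed, the kernel $P$ of reduction modulo $\ell^2$ is a pro-$\ell$ group of rank at most $4g^2$. If $\ell>g$ we take $P$. If $\ell\leq g$ we take the group of $g!$-th powers in a powerful subgroup of $P$ of bounded index \cite[Theorems 3.6 and 3.10]{DDMS}.

The compositum $K'$ of the fixed fields of the $\Gamma'_\ell$ has degree $\preceq H$. Put $k=4g^2$. By lemma~\ref{irr} there are $\gamma_1,\dots,\gamma_k\in\Gamma_\ell$ such that the elements $\gamma_i^{g!}N\gamma_i^{-g!}$ generate a $\Z_\ell$-algebra containing $M(K')\End(T_\ell)$. We need only $k$ elements because any spanning set of a submodule of $\End(T_\ell)$ contains a basis.

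Consider the affine $\Z$-scheme of all tuples $(N,\gamma_1,\dots,\gamma_k)$, where $\gamma_i\in\GSp_{2g}$ and $N\in\fsp_{2g}$ has square zero and rank at most $s$. We define three ideals in its coordinate ring:
\begin{itemize}
\item $\fa_1$ is generated by the $s\times s$ minors of $N$;
\item $\fa_2$ is generated by the determinants, in the space of all matrices, of $k$-tuples of words in the $\gamma_i^{g!}N\gamma_i^{-g!}$;
\item $\fa_3$ is generated by the determinants, in $\fsp_{2g}$, of tuples of conjugates of $N$ under the group generated by $1+N$ and the $\gamma_i$.
\end{itemize}
Take a complex point at which neither $\fa_1$ nor $\fa_2$ vanishes. The conjugates of $N$ then span an irreducible Lie algebra $\fg$. Each $\gamma_i^{g!}$ preserves the simple ideal $\fg_1$ containing $N$, so $\fg_1$ is already irreducible. By lemma~\ref{lie} we have $\fg=\fsp_{2g}$, so $\fa_3$ does not vanish.

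By the Nullstellensatz there are positive integers $C,c$ with $C(\fa_1\fa_2)^c\subseteq\fa_3$. At our $\Z_\ell$-point $\fa_1$ contains $\phi$ and $\fa_2$ contains $M(K')^k$, while $\fa_3$ measures the index of the span. So we may take $M=C(\phi M(K')^k)^c$.
\end{proof}

For $\ell\neq p$ let $R_\ell\leq\Gamma_\ell$ be the closed normal subgroup generated by $1+\Z_\ell N_\ell$. If $\ell\nmid Q$, the conjugates of $N$ span the irreducible module $\fsp_{2g}(\F_\ell)$, and both parts of lemma~\ref{gen} together give $R_\ell=\Sp(T_\ell)$. Combining this with lemmas~\ref{depth} and~\ref{gen}(ii), we see that $\prod_{\ell\neq p}R_\ell$ contains the principal congruence subgroup of level $QM^2\preceq H$.

Since $(t_\ell)$ is surjective, the prime-to-$p$ Galois image contains each group $1+\Z_\ell N_\ell$, placed in the $\ell$th factor. It therefore contains $\prod_{\ell\neq p}R_\ell$. Finally, the multiplier is the cyclotomic character, whose image has index at most $[K:\Q]$. This proves (b) and completes the proof of theorem~\ref{main}.

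\rmk Lemma~\ref{irr} holds for $\ell=p$ too. We omit $p$ from (b) because lemma~\ref{local} produces $1+N_p$ only modulo $p$.

\section{Ramification in an Isogeny Class}\label{sec:ram}

In this section we prove theorem~\ref{ram}. Let $s\geq1$ be the toric dimension of $A$ at $\p$, let $p$ be the residue characteristic, and put $n=2gr$. Fix an embedding $\Kbar\subset\C$ and a level $m\in\{3,4\}$ prime to $p$.

Let $X/\Z[1/m]$ be the moduli scheme of principally polarized abelian varieties of dimension $gr$ with level-$m$ structure, and write $B_x$ for the variety at a point $x$. There is a smooth projective toroidal compactification of $X$ over which the universal family extends to a semi-abelian scheme $\GG$ \cite[IV.6.7 and V.5.8]{FC}, and $\GG$ is quasi-projective \cite[XI.1.13]{R1}. Fix immersions of $X$ and of $\GG$ in a projective space $\PP$ over $\Z[1/m]$. Fix also forms $f_1,f_2,\dots$, finitely many and of equal degree, which cut out the complement of $\GG$ in its closure.

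Choose a level structure on $B$ and let $S\subset X(\Kbar)$ be the Galois orbit of the resulting point. Each $x\in S$ comes with an isogeny $\varphi_x:A^r\to B_x$ of degree $D$, and the ramification indices of $K(x)/K$ over $\p$ are at most $Ce$.

We have $h(B_x)\leq rh(A)+\frac12\log D$. The Weil height of $x$ is at most $C\max\{1,h(B_x)\}$ \cite[V.4]{FC}, and the Weil height of a torsion point of $B_x$ is at most linear in that of $x$ \cite[Theorem A]{Si}. Thus
\begin{equation}\label{ht}
h(P)\leq C(H+\log D)\qquad\text{for $x\in S$ and all torsion points $P\in B_x$.}
\end{equation}
Put $R=\lceil eH\log(3D)\log(3|S|)\rceil$. We will prove the following.

\begin{lemma}\label{cut}
Let $\overline W$ be an irreducible closed subvariety of the closure of $X_{\Kbar}$ in $\PP$, of positive dimension and of degree at most $\delta$, where $\delta\geq2$. Then $S\cap\overline W$ lies in a union of proper closed subvarieties of $\overline W$ of total degree at most $(R\delta)^c$.
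\end{lemma}

Starting from the components of $X_{\Kbar}$ and applying the lemma $\dim X$ times gives $|S|\leq R^c$. Since $|S|$ enters $R$ only through its logarithm, theorem~\ref{ram} follows.

To prove the lemma we lift $S$ to a level cover of $\overline W$. At each prime over $\p$ the lifted points occupy a very small proportion of the sheets. This makes an interpolation determinant so divisible by $\p$ that it vanishes.

A general projection of $\overline W$ onto a hypersurface gives a form of degree at most $\delta$ which vanishes on the singular locus but not on $\overline W$. Its zeros on $\overline W$ have degree at most $\delta^2$, so we may ignore them. Let $W$ be their complement in $\overline W\cap X$. It is smooth, and we may assume it meets $S$.

We first show that $W$ has large monodromy modulo most primes. Put $\eta=1/(2n^2+2)$. For a prime $b$, call a subspace $U\leq A[b]$ {\it admissible} if $U^\perp$ is isotropic of dimension $s$.

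\begin{lemma}\label{mono}
Let $Y\geq2$. For all but at most $\delta^cY^{1/2}$ primes $b\nmid6D$, the following holds. For every $x\in S\cap W$ and every admissible $U\leq A[b]$, the orbit of $\varphi_x(U^r)\leq B_x[b]$ under $\pi_1(W(\C),x)$ has more than $Y^\eta$ elements.
\end{lemma}

\begin{proof}
Let $\Lambda=H_1(B_x,\Z)$ and let $\Gamma\leq\GL(\Lambda)$ be the monodromy group. Fix a finite cover of $X(\C)$ by open semialgebraic sets on which the homology of the universal family is trivialized. Only finitely many transition matrices occur. By the bound of Milnor and Thom \cite{M}, these sets meet $W(\C)$ in at most $\delta^c$ connected components. Choosing a spanning tree in the nerve of the resulting cover of $W(\C)$, we find that $\Gamma$ is generated by products of at most $\delta^c$ transition matrices. These products have entries at most $\exp(\delta^c)$. Among them choose $\gamma_1,\dots,\gamma_k$, with $k\leq n^2$, which generate the algebra $\Q[\Gamma]\subseteq\End(\Lambda_\Q)$. Put $\OO=\Q[\Gamma]\cap\End(\Lambda)$.

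Every $\gamma\in\Gamma$ is congruent to $1$ modulo $m$, so its eigenvalues generate a torsion-free group. Hence $\gamma\in\Q[\gamma^j]$ for all $j\geq1$. It follows that for $1\leq j_1,\dots,j_k\leq Y^\eta$ the ring generated by the $\gamma_i^{j_i}$ has finite index in $\OO$. Words of length at most $n^2$ span it over $\Q$, so the index is at most $\exp(\delta^cY^\eta)$. We discard the primes dividing one of these indices. There are at most $\delta^cY^{\eta(n^2+1)}=\delta^cY^{1/2}$ of them, and by parallel transport the same set serves for every $x$.

Suppose $b\nmid6D$ has not been discarded and some orbit has at most $Y^\eta$ elements. Use $\varphi_x$ to identify $\Lambda_\Q$ with $H_1(A,\Q)^r$ and $\Lambda\otimes\Z_b$ with $T_b^r$. Each $\gamma_i$ has a power $\gamma_i^{j_i}$ with $j_i\leq Y^\eta$ which preserves $U^r$, so $\OO/b\OO$ preserves $U^r$.

Because $\gamma\in\Q[\gamma^j]$, the algebra $\Q[\Gamma]$ is spanned by the identity component of the Zariski closure of $\Gamma$. By Andr\'e's theorem \cite[Theorem 1]{A}, that group is normalized by the generic Mumford--Tate group of $W$. The latter contains the Mumford--Tate group of $B_x$, which is $\GSp_{2g}$ acting diagonally. So $\Sp(T_b)$ normalizes $\OO\otimes\Z_b$, and $\OO/b\OO$ preserves $U^r$ for every admissible $U$.

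Every line $l\leq A[b]$ is an intersection of admissible subspaces. Indeed, given $z\notin l$, pick $t\in l^\perp$ not orthogonal to $z$, take a Lagrangian containing $l$ and $t$, and choose $U^\perp\ni t$ inside it. Therefore $\OO/b\OO$ preserves $l^r$ for every line $l$. It thus consists of $r\times r$ matrices of scalars and commutes with $\Sp(A[b])$.

Consequently $\Sp(T_b)$ acts on $\OO\otimes\Z_b$ through a pro-$b$ group. As $\Sp(T_b)$ is topologically perfect for $b\geq 5$, it acts trivially. So $\Gamma$ commutes with $\Sp_{2g}$, and in particular with the complex structure of $B_x$. It also preserves the polarization, so it is finite. But then the period map of $W$ is constant, which contradicts $\dim W>0$.
\end{proof}

We will use $J$ primes of size about $Y$, where $J$ is a constant to be fixed in lemma~\ref{rank}. We put $Y=(R\lceil\delta\rceil)^{c_1}$ for an integer $c_1$ which is sufficiently large in terms of $g$, $r$ and $J$. In particular $R$, $\delta$, $J$ and any given constant $C$ are at most $Y$. From now on {\it exponents denoted by $c$ do not depend on $J$ or $c_1$}.

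\begin{lemma}\label{primes}
There are distinct primes $b_1,\dots,b_J\in[Y,2Y]$, not dividing $6pD$ and satisfying the conclusion of lemma~\ref{mono}, with the following property. Every subgroup $\wt\Gamma\leq\prod\GL_n(\F_{b_i})$ with projections $\Gamma_i$ satisfies $|\wt\Gamma|\geq Y^{-\eta J/2}\prod|\Gamma_i|$.
\end{lemma}

\begin{proof}
Suppose $b_1,\dots,b_{i-1}$ have been chosen, and let $q\leq Y^{cJ}$ be the product of the orders of the corresponding groups $\GL_n$. By Goursat's lemma it suffices to find $b=b_i$ with $\gcd(q,|\GL_n(\F_b)|)\leq Y^{\eta/2}$.

If $b\nmid q$ and this inequality fails, then $b^j\equiv1\bmod t$ for some $j\leq n$ and some divisor $t>Y^{\eta/2n}$ of $q$. Each such congruence has at most $2n^{\omega(t)}$ solutions modulo $t$, where $\omega(t)$ is the number of prime factors of $t$. By the divisor bound, at most $Y^{1-\eta/2n+o(1)}$ integers in $[Y,2Y]$ are excluded in this way. The divisors of $6pDq$ and the exceptions in lemma~\ref{mono} exclude at most $Y^{2/3}$ further primes. For large $Y$ some prime remains.
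\end{proof}

For each $i$, the isomorphisms $\varphi:A[b_i]^r\to B_x[b_i]$, with $x$ varying in $W$, form a finite \'etale cover of $W$. Each $x\in S\cap W$ has a lift $\tilde x$ to the fiber product of these $J$ covers, given by $\varphi_x$. The fiber product has at most $Y^{cJ}$ components. Fix a component $\wt W$ containing some of these lifts, and let $\wt S$ be the set of lifts which lie on it.

Let $W_i$ be the image of $\wt W$ in the $i$th cover. Then $W_i\to W$ is Galois. Its group $\Gamma_i\leq\GL(A[b_i]^r)$ is identified by $\varphi_x$ with the monodromy group modulo $b_i$, for any $\tilde x\in\wt S$. Let $L$ be the degree of $\wt W\to W$. By lemma~\ref{primes},
\begin{equation}\label{L}
L\geq Y^{-\eta J/2}\prod|\Gamma_i|.
\end{equation}

We need some crude degree estimates. For a rational function $f$ on a connected finite cover of $W$, let $\deg f$ be the degree of its polar divisor on the normalization of $\overline W$ in that cover, measured against the pullback of $\OO(1)$. The zero divisor has the same degree, and $\deg$ is subadditive under sums, products and quotients. We use three further facts.

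\smallskip
(D1) {\it If $P$ is a $b_i$-torsion section over $W_i$, then a ratio of linear forms in the coordinates of $P$ has degree at most $Y^c$.} Cut $W$ by a general linear space to get a curve. By repeated doubling and addition, multiplication by $b_i$ is given locally by forms of degree at most $b_i^c$. So by B\'ezout's theorem the $b_i$-torsion over the curve has degree at most $(\delta b_i)^c$. The claim follows because $|\Gamma_i|\leq b_i^{n^2}$.

\smallskip
(D2) {\it The elementary symmetric functions of the $\Gamma_i$-conjugates of $f$ have poles bounded by one divisor of degree $\deg f$.} The pushforward of the polar divisor of $f$ is such a divisor.

\smallskip
(D3) {\it If $E$ is an effective divisor on the normalization of $\overline W$, then $h^0(E)\leq\delta(\deg E+1)^{\dim W}$.} Pushing $E$ forward under a finite linear projection embeds $H^0(E)$ in $H^0(\OO(\deg E))$. The dimension of the latter is bounded by induction, using general hyperplane sections.

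\smallskip
Embed $W_i$ in a projective space by applying the Segre map to the images of a basis of $A[b_i]^r$. Choose a ratio $y_i$ of integral linear forms in these coordinates which is regular at all points over $S\cap W$ and injective on each of the fibers over $S\cap W$. We need only avoid $|S|Y^c$ hyperplanes, so the coefficients can be taken of size at most $|S|Y^c$. By (D1) and \eqref{ht},
\begin{equation}\label{y}
\deg y_i\leq Y^c,\qquad h(y_i(\tilde x))\leq Y\quad\text{for }\tilde x\in\wt S.
\end{equation}
Put $k=Y^{2n^2}$, so that $k\geq|\Gamma_i|$. The monomials $\prod y_i^{j_i}$ with $0\leq j_i\leq k$ span all functions on a fiber of $\wt W$ over $S\cap W$. We can therefore choose $L$ of them, say $F_1,\dots,F_L$, which are linearly independent on $\wt W$.

For any $L$ points $\tilde x_1,\dots,\tilde x_L\in\wt S$, consider the determinant $\Delta=\det(F_\alpha(\tilde x_\beta))$. Let $\varpi\in K$ be a uniformizer at $\p$, and put $t=kY^5$.

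\begin{lemma}\label{rank}
If $J$ is large enough in terms of $g$ and $r$, then for every prime $w$ of $\Kbar$ over $\p$ we have
$$|\Delta|_w\leq|\varpi|_w^{tL/2}\prod_{\beta,i}\max\{1,|y_i(\tilde x_\beta)|_w\}^{k}.$$
\end{lemma}

\begin{proof}
Let $\OO_w$ be the valuation ring of $w$, and normalize the valuation by $\ord\varpi=1$. The residue field is infinite, so there is a unit $\xi$ such that $|1+\xi y_i|_w=\max\{1,|y_i|_w\}$ at all points over $S\cap W$, for every $i$. At these points $z_i=y_i/(1+\xi y_i)$ is integral, and
$$y_i^j/(1+\xi y_i)^k=z_i^j(1-\xi z_i)^{k-j}.$$
So it suffices to prove $\ord\det(F'_\alpha(\tilde x_\beta))\geq tL/2$ whenever the $F'_\alpha\in\OO_w[z_1,\dots,z_J]$ have degree at most $k$ in each variable.

\smallskip
{\it The good sheets.} Fix $i$ and write $b=b_i$. The {\it finite part} of the $b$-torsion of an abelian variety is the subgroup of points which extend to its semi-abelian model over $\OO_w$. The finite part $U$ of $A[b]$ is admissible by Grothendieck's orthogonality theorem \cite{G}. Isogenies extend to semi-abelian models and $b\nmid D$, so the finite part of $B_x[b]$ is $\varphi_x(U^r)$.

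For $\tilde x\in\wt S$, call a point $\varphi$ of $W_i$ over $x$ {\it good} if $\varphi(U^r)$ is the finite part of $B_x[b]$. The image of $\tilde x$ is good. The number $d_i$ of good points over $x$ is the order of the stabilizer of $U^r$ in $\Gamma_i$. It does not depend on $\tilde x$, and $d_i\leq Y^{-\eta}|\Gamma_i|$ by lemma~\ref{mono}. By \eqref{L},
\begin{equation}\label{sheets}
\prod d_i\leq Y^{-\eta J/2}L.
\end{equation}

\smallskip
{\it Detecting the good sheets.} Give each $P\in B_x[b]$, $x\in S$, projective coordinates in $\OO_w$, one of which is $1$. Then $P$ lies in the finite part if and only if its reduction lies in $\GG$, that is, if and only if some $f_j(P)$ is a unit.

We now use the hypothesis on ramification. The variety $B_x$ is semistable at $w$ over $K(x)$, and $b\neq p$, so inertia acts on $B_x[b]$ through a group of order dividing $b$. Hence $P$ is defined over an extension of $K$ with ramification index at most $Ceb\leq Y^3$ at $w$. If $P$ is not in the finite part, it follows that $\ord f_j(P)\geq Y^{-3}$ for all $j$.

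Choose a linear form $\lambda$ over $\OO_w$ which is a unit at all these finitely many $P$. Choose an $\OO_w$-linear combination $f$ of the $f_j$ which is a unit at those $P$ lying in a finite part. With $u$ running over a basis of $U^r$, define rational functions on $W_i$ by
$$\psi(\varphi)=\prod_u\frac{f}{\lambda^{\deg f}}\bigl(\varphi(u)\bigr),\qquad
\varepsilon=\frac{\psi^{2tY^3}}{\psi^{2tY^3}+\varpi^t}.$$
On the fiber over $x$, for $\tilde x\in\wt S$, the function $\psi$ is a unit at the good points and has valuation at least $Y^{-3}$ at the others. So $\varepsilon$ is regular on that fiber. Modulo $\varpi^t$ it equals $1$ at the good points and $0$ at the others. By (D1) and \eqref{y} we have $\deg(\varepsilon z_i)\leq Y^c$.

\smallskip
{\it Lowering the rank.} Write
$$\prod_{\gamma\in\Gamma_i}\bigl(T-\gamma(\varepsilon z_i)\bigr)=\sum_j a_{i,j}T^{|\Gamma_i|-j},\qquad a_{i,0}=1.$$
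The $a_{i,j}$ are rational functions on $W$, regular and $w$-integral at each $x$ with $\tilde x\in\wt S$. By (D2) their poles are bounded by a divisor $E_i$ of degree at most $Y^c$. Modulo $\varpi^t$, the polynomial $\sum_{j\leq d_i}a_{i,j}(x)T^{d_i-j}$ is the product of the $T-z_i(\varphi)$ over the good points $\varphi$. Since $\tilde x$ is good,
$$z_i^{d_i}+a_{i,1}z_i^{d_i-1}+\dots+a_{i,d_i}\equiv0\pmod{\varpi^t}\qquad\text{on }\wt S.$$
Divide each $F'_\alpha$ by these $J$ monic polynomials. On $\wt S$ it becomes congruent modulo $\varpi^t$ to a combination of the monomials $\prod z_i^{j_i}$ with $j_i<d_i$. The coefficients are polynomials over $\OO_w$ in the $a_{i,j}$, of degree at most $k$ for each $i$, so they lie in $H^0(k\sum E_i)$. By (D3) and \eqref{sheets}, all these combinations lie in a $\Kbar$-vector space of dimension at most
$$\delta(JkY^c+1)^{\dim W}\prod d_i\leq Y^{c_2-\eta J/2}L,$$
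where $c_2$ depends only on $g$ and $r$.

We fix $J$ with $\eta J/2\geq c_2+1$, so that this dimension is at most $L/2$. Then the matrix $(F'_\alpha(\tilde x_\beta))$ is congruent modulo $\varpi^t$ to a matrix over $\OO_w$ of rank at most $L/2$. After row operations over $\OO_w$, at least $L/2$ of its rows are divisible by $\varpi^t$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of lemma~\ref{cut}]
Suppose $\Delta\neq0$. At the places not over $\p$, the bound of lemma~\ref{rank} holds trivially without the factor involving $\varpi$, provided we insert $L!$ at the archimedean places. The product formula and \eqref{y} give
$$\frac{tL}{2}\cdot\frac{\log2}{[K:\Q]}\leq L\log L+LJkY.$$
Since $L\leq k^J$, this says $t\leq6[K:\Q]JkY\leq kY^4$, contrary to the choice of $t$.

So $\Delta=0$ for every choice of $L$ points of $\wt S$. Hence some non-trivial linear combination $F$ of the $F_\alpha$ vanishes on all of $\wt S$. The function $F$ is non-zero on $\wt W$, is regular on $\wt S$, and has degree at most $Y^{cJ}$. The image of its zero divisor is a proper closed subset of $\overline W$, of degree at most $Y^{cJ}$, which contains every $x$ with $\tilde x\in\wt S$.

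Take the union over the at most $Y^{cJ}$ components $\wt W$. Since $J$ and $c_1$ depend only on $g$ and $r$, the total degree is at most a fixed power of $R\delta$. This proves the lemma, and with it theorem~\ref{ram}.
\end{proof}

\end{document}
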